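\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Free boundaries in singular obstacle problems]{Sharp free boundary regularity for singular obstacle problems with the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary of nonnegative minimizers of $\int |\nabla u|^p/p+u^\gamma$, for $1<p<\infty$ and $0<\gamma<1$. In every dimension we prove that it is a $C^\infty$ hypersurface outside a closed set of codimension larger than one. In the plane we show that it consists of smooth curves and isolated zeros of $u$, and that isolated zeros can occur if and only if
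$$
p>2\quad\text{and}\quad\gamma\ge\frac{2p}{2+p\sqrt{p-1}}.
$$
A count of nodal domains takes the place of the monotonicity formula.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the free boundary in the singular obstacle problem for the $p$-Laplacian. Given an open set $\Omega\subset\R^n$, $n\ge2$, and exponents $1<p<\infty$, $0<\gamma<1$, we consider nonnegative local minimizers of the Alt--Phillips functional
\begin{equation}\label{J}
J(u):=\int\left(\frac{|\nabla u|^p}{p}+u^\gamma\right)dx.
\end{equation}
They satisfy
\begin{equation}\label{EL}
\Delta_pu=\gamma u^{\gamma-1}\quad\text{in }\{u>0\},
\end{equation}
and both $u$ and $\nabla u$ vanish on the free boundary
$$
\Gamma:=\partial\{u>0\}\cap\Omega.
$$
For $p\neq2$, the operator therefore loses uniform ellipticity at the very points where the right hand side is infinite. The question is whether $\Gamma$ is nevertheless smooth.

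For $p=2$ the theory goes back to Phillips \cite{P1,P2} and to Alt and Phillips \cite{AP}, who proved that $\Gamma$ is regular almost everywhere, and everywhere in the plane. Flat free boundaries are $C^{1,\alpha}$ \cite{AP,DSS} and in fact $C^\infty$ \cite{RR,CT}. By the monotonicity formula of Weiss \cite{W}, blow-ups are homogeneous and the singular set has dimension at most $n-3$. In $\R^3$, singular points exist for $\gamma$ near $1$ \cite{SY} and do not exist for $\gamma\le2/3$ \cite{FR}.

For $p\ne2$, the regularity of minimizers was studied by Leit\~ao, de Queiroz and Teixeira \cite{LQT}. Ara\'ujo, Teymurazyan and Voskanyan \cite{ATV} then estimated the growth at the free boundary for $p\ge2$ and general obstacles $\varphi$, with $(u-\varphi)^\gamma$ in place of $u^\gamma$. The functional \eqref{J} is the model for the degenerate points of their problem, since near a critical point a smooth obstacle disappears under the natural rescaling. What is known about $\Gamma$ itself is measure theoretic. For $p\ge2$, it has locally finite $\Hm^{n-1}$ measure \cite{ATU}, and Teymurazyan \cite{T} recently proved that it is rectifiable; see \cite{AU} for the two-phase problem. To our knowledge, it was not known that $\Gamma$ is $C^1$ near even one of its points. The limit case $\gamma=0$ is better understood. There flat free boundaries are smooth \cite{DP}, and De Rosa, Neumayer and Yu \cite{DNY} showed that the singular set has codimension larger than two, and is empty in the plane, for every $p$.

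\medskip

We first prove that, in every dimension, $\Gamma$ is a $C^\infty$ hypersurface outside a closed set $\Sigma$ with
\begin{equation}\label{dim}
\dim_{\Hm}\Sigma\le n-\max\left\{1,\,2-\frac{p\gamma}{p-\gamma}\right\}-\delta,
\end{equation}
where $\delta=\delta(n,p,\gamma)>0$ (Theorems \ref{t:smooth} and \ref{t:dim}). Our main result (Theorem \ref{t:main}) settles the regularity problem in the plane for all $p$ and $\gamma$. We show that \textit{every singular point is an isolated zero of $u$}, and that minimizers with such points exist \textit{if and only if}
\begin{equation}\label{crit}
p>2\quad\text{and}\quad\gamma\ge\gamma_*(p):=\frac{2p}{2+p\sqrt{p-1}}.
\end{equation}
One has $\gamma_*(p)<1$ for every $p>2$, and $\gamma_*(p)\to0$ as $p\to\infty$. For instance, $\gamma_*(5)=5/6$ and $\gamma_*(10)=5/8$. Thus planar regularity, which holds for $p=2$ \cite{AP} and for $\gamma=0$ \cite{DNY}, breaks down across an explicit curve. In the range \eqref{crit} there are singular sets of dimension $n-2$ in $\R^n$, so the bound $n-3$ of the linear theory fails. We do not determine the optimal dimension of $\Sigma$ for $n\ge3$, and we do not treat non-constant obstacles.

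\medskip

The main difficulty is that no formula of Weiss type is available (compare \cite[Section 3]{DNY}). Moreover, the energy in $B_R\subset\R^2$ grows faster than $R^2$, so the stability estimates that suffice for $\gamma=0$ no longer rule out singularities. A priori, $u$ could have holes at all scales around a singular point. We exclude this by comparing $u$ with its own reflections, dilations and translations. The difference of two minimizers has no compactly contained nodal domain, and so it can oscillate only finitely many times along an axis of symmetry. With reflections, this shows that blow-ups are symmetric. With dilations, it shows that blow-ups of symmetric minimizers are homogeneous. With translations, it removes the holes. The use of nodal lines to study stable planar solutions is in the spirit of Cabr\'e and Chanillo \cite{CC}. The exponent $\gamma_*$ is then obtained from a test function of Farina's type \cite{F} and an explicit calibration.

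\medskip

Section \ref{s:basic} contains the basic estimates. Flat free boundaries are treated in Section \ref{s:flat}, and \eqref{dim} is proved in Section \ref{s:dim}. Sections \ref{s:nodal} and \ref{s:blow} carry out the planar analysis, and Section \ref{s:crit} identifies the critical exponent. Two technical lemmas are proved in Appendix \ref{A}, and the results we quote are stated in Appendix \ref{B}.

\subsection*{Notations and assumptions}
A \textit{minimizer} in $\Omega$ is a nonnegative $u\in W^{1,p}_{\rm loc}(\Omega)$ that minimizes $J$ among its nonnegative compactly supported perturbations. It is \textit{global} if $\Omega=\R^n$. Constants $c$, $C$ are \textit{universal}, i.e., depend only on $n,p,\gamma$, unless stated otherwise. We write $x=(x',x_n)$, $p'=p/(p-1)$, and
$$
\beta:=\frac{p}{p-\gamma},\qquad a:=\gamma\beta=p(\beta-1),\qquad s:=\frac a{p'}=a+1-\beta\in(0,1).
$$
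To each $u$ we associate the function $w\ge0$ defined by
$$
u=c_0w^\beta,\qquad c_0^{p-\gamma}=p'\beta^{-p},
$$
and we also call $w$ a minimizer. Likewise $w_k$ corresponds to $u_k$, $\bar w$ to $\bar u$, and so on. In terms of $w$, the energy is a multiple of $\int w^a(|\nabla w|^p+p-1)$, and \eqref{EL} reads
\begin{equation}\label{w}
w\,\Delta_pw=s\,(1-|\nabla w|^p)\quad\text{in }\{w>0\}.
\end{equation}
We set
$$
G=G(u):=\{\nabla u\ne0\},\qquad A(\xi):=|\xi|^{p-2}I+(p-2)|\xi|^{p-4}\xi\otimes\xi .
$$
The rescalings $w_r(x):=w(rx)/r$ are minimizers. If $0\in\Gamma$, their subsequential limits as $r\to0$ are the \textit{blow-ups} at $0$. For global $w$, the limits as $r\to\infty$ are the \textit{blow-downs}. By a diagonal argument, a blow-up at $0$ of a blow-up (blow-down) is again a blow-up (blow-down). A point of $\Gamma$ is \textit{regular} if some blow-up there is a half-space solution $w=(x\cdot e)_+$, $|e|=1$. The remaining points of $\Gamma$ are \textit{singular} and form the set $\Sigma=\Sigma(u)$.

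\section{Basic estimates}\label{s:basic}

The first lemma is essentially known \cite{LQT,ATV,ATU}. We recall the proof because we need universal constants and all $p>1$.

\begin{lemma}\label{l:basic}
Let $u$ be a minimizer in $\Omega$.
\begin{enumerate}
\item[(a)] The function $u$ is $C^1$ and $p$-subharmonic, it is analytic in $G$, and $\nabla u=0$ on $\{u=0\}$. If $B_{4r}(x)\subset\Omega$, then
\begin{equation}\label{harnack}
\sup_{B_r(x)}w\le C(w(x)+r).
\end{equation}
If $w(x)>0$ and $B_{Cw(x)}(x)\subset\Omega$, then $|\nabla w(x)|\le C$.
\item[(b)] If $x\in\overline{\{w>0\}}$ and $B_r(x)\Subset\Omega$, then $\sup_{B_r(x)}w\ge cr$.
\item[(c)] A locally bounded sequence of minimizers has a subsequence converging to a minimizer $\bar u$ in $C^1_{\rm loc}$, and smoothly on compact subsets of $G(\bar u)$. Limits of free boundary points are free boundary points of $\bar u$.
\end{enumerate}
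\end{lemma}

\begin{proof}
Since $|t_1^\gamma-t_2^\gamma|\le1+|t_1-t_2|^p$, the functions $\pm u$ belong to De Giorgi classes. Hence $u$ is continuous, and \eqref{harnack} follows from (B1) by scaling. If $w(x)=\rho>0$, then \eqref{harnack}, applied at $x$ and at nearby points, shows that $w$ is comparable to $\rho$ in $B_{c\rho}(x)$. The interior estimates (B2) then bound $|\nabla w(x)|$. In particular $|\nabla u|\le Cw^{\beta-1}$ near $\{u=0\}$, and (a) follows.

In (b) we may assume $u(x)>0$. If $M=\sup_{B_r(x)}u$, then $\Delta_pu\ge\gamma M^{\gamma-1}$ in $\{u>0\}\cap B_r(x)$. By comparison, $u$ exceeds $cM^{(\gamma-1)/(p-1)}|y-x|^{p'}$ at some $y\in\partial B_r(x)$. This gives $M\ge cr^\beta$.

The convergence in (c) follows from (a) and (B2). Since it holds in $C^1_{\rm loc}$, minimality passes to the limit by gluing competitors with a cutoff. The last assertion follows from (b).
\end{proof}

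Next comes a gradient bound of Modica's type \cite{M}.

\begin{lemma}\label{l:modica}
A global minimizer satisfies $|\nabla w|\le1$ in $\{w>0\}$. If equality holds at a point, then the component of $\{w>0\}$ containing it is a half-space, on which $w$ is the distance to the boundary.
\end{lemma}

\begin{proof}
Where $w>0$ and $\nabla w\ne0$, differentiating \eqref{w} gives, for $v=\partial_ew$,
\begin{equation}\label{diff}
\Div(A(\nabla w)\nabla v)+\frac{sp}{w}|\nabla w|^{p-2}\nabla w\cdot\nabla v=-\frac{s(1-|\nabla w|^p)}{w^2}\,v .
\end{equation}
By Lemma \ref{l:basic}, $L:=\sup|\nabla w|$ is finite. Suppose $L>0$, take $x_k$ with $|\nabla w(x_k)|\to L$, and rescale around $x_k$ by the factor $w(x_k)$. In the limit we get a minimizer $\bar w$ with $\bar w(0)=1$, $|\nabla\bar w|\le L$ and $\nabla\bar w(0)=Le$, $|e|=1$. Since $\partial_e\bar w$ has a maximum at $0$, \eqref{diff} gives $L\le1$.

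If $\nabla w(x)=e$ is a unit vector, then near $x$ we have $0\le1-|\nabla w|^p\le p(1-v)$. The strong maximum principle applied to $1-v$ gives $v\equiv1$ near $x$. Hence $\nabla w\equiv e$ on the whole component.
\end{proof}

As a consequence, \eqref{w} holds in the viscosity sense up to the free boundary.

\begin{lemma}\label{l:visc}
Let $w$ be a minimizer and $z\in\overline{\{w>0\}}\cap\Omega$. Let $\phi$ be smooth, with $\phi(z)=w(z)$ and $\nabla\phi(z)\ne0$. If $\phi\le w$ near $z$, then $\phi\Delta_p\phi\le s(1-|\nabla\phi|^p)$ at $z$. If $w\le\phi_+$ near $z$, the reverse inequality holds.
\end{lemma}

\begin{proof}
For $w(z)>0$ this follows from \eqref{w}. Let $z\in\Gamma$, $\nabla\phi(z)=\lambda e_n$ with $\lambda>0$, and let $\bar w\not\equiv0$ be a blow-up at $z$. In the first case $\bar w\ge\lambda x_n$, so $\lambda\le1$ by Lemma \ref{l:modica}. In the second case $\bar w\le\lambda(x_n)_+$. Let $\lambda_0\in(0,\lambda]$ be the supremum of $\bar w/x_n$ in $\{x_n>0\}$. Translating and dilating a maximizing sequence of points to $e_n$, we obtain a minimizer which touches $\lambda_0x_n$ from below at $e_n$. Then \eqref{w} gives $\lambda_0\ge1$.
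\end{proof}

\begin{lemma}\label{l:lift}
The function $w=|x_n|$ is not a global minimizer. If $n=2$ and $p\le2$, no global minimizer $u$ is homogeneous of degree $\beta$ and positive in $\R^2\setminus\{0\}$.
\end{lemma}

\begin{proof}
A global minimizer that depends only on $x_n$ is a minimizer in $\R$, as one sees by cutting off competitors on long cylinders. So in both cases we would have a $\beta$-homogeneous minimizer $u$ in $\R^k$, positive away from $0$, with
$$
k-2+(\beta-1)(p-2)\le0 .
$$
Since $|\nabla u|^{p-1}=O(|x|^s)$ and $u^{\gamma-1}=O(|x|^{s-1})$, equation \eqref{EL} holds weakly across the origin. Let $\eta=1$ in $B_R$, $\eta=2-\log|x|/\log R$ in $B_{R^2}\setminus B_R$, and $\eta=0$ elsewhere. Subtracting the first variation, we get for large $R$
$$
0\le J(u+\eta)-J(u)\le C\int|\nabla u|^{p-2}|\nabla\eta|^2+\int\left((u+\eta)^\gamma-u^\gamma-\gamma u^{\gamma-1}\eta\right),
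$$
where $C$ may depend on $u$. The first term is $O(1/\log R)$. The last integrand is nonpositive, and on $B_1$ it is negative and independent of $R$. This is a contradiction.
\end{proof}

\section{Flat free boundaries}\label{s:flat}

We follow De Silva's scheme \cite{DS}, which was applied to \eqref{w} with $p=2$ in \cite{DSS}. Set $M:=1+n/(p-1)$, $d_0:=1/(3\sqrt M)$ and
$$
\mathcal C:=\{|x'|\le1,\ |x_n|\le d_0\},\qquad T:=\mathcal C\cap\{x_n=d_0\}.
$$

\begin{lemma}\label{l:barrier}
There is a universal $c_1>0$ with the following property. Let $w$ be a minimizer near $\mathcal C$, and $0<\eps\le c_1$.
\begin{enumerate}
\item[(a)] If $w\ge(x_n)_+$ in $\mathcal C$ and $w\ge x_n+\eps$ on $T$, then $w\ge(x_n+c_1\eps)_+$ in $B_{c_1}$.
\item[(b)] If $w\le(x_n)_+$ in $\mathcal C$ and $w\le x_n-\eps$ on $T$, then $w\le(x_n-c_1\eps)_+$ in $B_{c_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $g:=M(x_n+2d_0)^2-|x'|^2$ has $g(0)=4/9$, and in $\mathcal C$ it satisfies
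$$
g\le1-|x'|^2,\qquad\partial_ng\ge2Md_0,\qquad\Delta_{x'}g+(p-1)\partial_{nn}g\ge2 .
$$
For small $\eps$, the functions $\phi^\pm:=x_n\pm\eps g$ therefore satisfy $\pm(|\nabla\phi^\pm|-1)>0$ and $\pm\Delta_p\phi^\pm>0$.

In case (a), $\phi^+\le w$ on $\partial\mathcal C$. If $t:=\max_{\mathcal C}(\phi^+-w)$ were positive, $\phi^+-t$ would touch $w$ from below at an interior point, contradicting Lemma \ref{l:visc}. In case (b), let $t$ be the maximum of $w-\phi^-$ over the closure of $\{w>0\}\cap\mathcal C$. This set lies in $\{x_n\ge0\}$, and $w\le\phi^-$ where it meets $\partial\mathcal C$. If $t>0$, then $(\phi^-+t)_+$ touches $w$ from above at an interior point, again a contradiction. Hence $w\ge\phi^+$ in case (a), and $w\le(\phi^-)_+$ in case (b).
\end{proof}

\begin{lemma}\label{l:improve}
There are universal $\eps_0,r_0>0$ with the following property. If $w$ is a minimizer in $B_1$ with $0\in\Gamma$, and for some $\eps\le\eps_0$
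\begin{equation}\label{flat}
(x_n-\eps)_+\le w\le(x_n+\eps)_+\quad\text{in }B_1,
\end{equation}
then there is a unit vector $e$, with $|e-e_n|\le C\eps$, such that
$$
(x\cdot e-\eps r_0/2)_+\le w\le(x\cdot e+\eps r_0/2)_+\quad\text{in }B_{r_0}.
$$
\end{lemma}

\begin{proof}
\textit{Step 1.} Suppose that $y\in\overline{\{w>0\}}$ and
$$
(x_n+\sigma_1)_+\le w\le(x_n+\sigma_2)_+\quad\text{in }B_r(y),
$$
where $(\sigma_2-\sigma_1)/r$ is small. We claim that in $B_{cr}(y)$ one of the two bounds improves by $c(\sigma_2-\sigma_1)$.

Normalize $y=0$ and $r=4$. Where $x_n+\sigma_1$ is bounded away from zero, interior estimates show that $\nabla w$ is close to $e_n$. By \eqref{w}, $w-x_n$ solves there a linear uniformly elliptic equation with bounded coefficients and no zero order term. So the Harnack inequality applies to $w-x_n-\sigma_1$ and to $x_n+\sigma_2-w$. This proves the claim if $\sigma_1\ge c_1/4$. Otherwise $|\sigma_i|\le c_1/2$, because $\sigma_2\ge0$. One of the two functions is at least $(\sigma_2-\sigma_1)/2$ at $e_n$, and hence at least $c(\sigma_2-\sigma_1)$ on the corresponding set $T-\sigma_ie_n$. The claim now follows from Lemma \ref{l:barrier}.

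\textit{Step 2.} Fix $r_0$, to be chosen below, and suppose the lemma fails for $w_k$ and $\eps_k\to0$. Define $\psi_k:=(w_k-x_n)/\eps_k$ on $\overline{\{w_k>0\}}$. By iteration of Step 1, the oscillation of $\psi_k$ in $B_r(y)$ is at most $Cr^\alpha$ for $y\in\overline{\{w_k>0\}}\cap \overline{B_{1/2}}$ and $r\ge C\eps_k$. Along a subsequence, the graphs of $\psi_k$ thus converge to the graph of a continuous function $\psi$ on $\overline{B_{1/2}}\cap\{x_n\ge0\}$, with $|\psi|\le1$ and $\psi(0)=0$.

Let $\phi$ be smooth, and let $\psi-\phi$ have a local minimum, relative to $\{x_n\ge0\}$, at $z\in B_{1/2}$. We may assume it is strict. For suitable bounded constants $b_k$, the function $\phi_k:=x_n+\eps_k(\phi+b_k)$ touches $w_k$ from below, relative to $\overline{\{w_k>0\}}$, at points $z_k\to z$. As $\phi_k$ is increasing in $x_n$, \eqref{flat} shows that $\phi_k\le w_k$ in a full neighborhood of $z_k$. Apply Lemma \ref{l:visc}, divide by $\eps_k$, and let $k\to\infty$. Since $sp=(p-1)a$, we obtain
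\begin{equation}\label{lin}
x_n\big(\Delta_{x'}\phi+(p-1)\partial_{nn}\phi\big)+(p-1)a\,\partial_n\phi\le0\quad\text{at }z .
\end{equation}
The reverse inequality holds at local maxima.

By Lemma \ref{l:linear}, $|\psi-b\cdot x'|\le C|x|^2$ for some $|b|\le C$. Choose $r_0$ universal so that the right hand side is at most $r_0/8$ in $B_{2r_0}$. Then, for large $k$, the conclusion of the lemma holds for $w_k$ with $e$ parallel to $(\eps_kb,1)$, a contradiction.
\end{proof}

We can now prove that the regular part of the free boundary is smooth.

\begin{theorem}\label{t:smooth}
Near a regular point, $\Gamma$ is a $C^\infty$ hypersurface, $u$ vanishes on one side of it, and $w$ is $C^\infty$ up to $\Gamma$ on the other. The set $\Sigma$ is closed. Moreover, if minimizers $u_k$ converge to $u$ and $x_k\in\Sigma(u_k)$ converge to $x\in\Omega$, then $x\in\Sigma(u)$.
\end{theorem}

\begin{proof}
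By Lemma \ref{l:basic}(b), a minimizer uniformly close to a half-space solution satisfies \eqref{flat} after a rotation and a dilation. We iterate Lemma \ref{l:improve} at all nearby free boundary points and use interior estimates. It follows that $\Gamma$ is a $C^{1,\alpha}$ graph consisting of regular points, and that $w$ is $C^{1,\alpha}$ up to $\Gamma$, with $|\nabla w|=1$ there. This gives the last two assertions.

If $0\in\Gamma$ is regular and $\nabla w(0)=e_n$, define $h\in C^{1,\alpha}$ in a small half-ball by $w(y',h(y))=y_n$. In the new variables the energy is a multiple of
$$
\int y_n^a\,F(\nabla h)\,dy,\qquad F(\xi):=\xi_n^{1-p}(1+|\xi'|^2)^{p/2}+(p-1)\xi_n .
$$
Hence $\Div(y_n^aDF(\nabla h))=0$ for $y_n>0$. The conormal derivative vanishes on $\{y_n=0\}$, because $a>0$. Near $e_n$, $F$ is smooth and uniformly convex, since $D^2F(e_n)=pA(e_n)$. By (B3), $h$ is $C^\infty$ up to $\{y_n=0\}$.
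\end{proof}

In particular, blow-ups and blow-downs at a singular point are singular at the origin. We end this section with a criterion for regularity.

\begin{lemma}\label{l:half}
Let $w$ be a global minimizer, and let $D$ be a union of components of $\{w>0\}\cap B_r$. If $0\in\partial D$ and $D\subset\{x_n>0\}$, then $w=x_n$ in $\{x_n>0\}$, and $0$ is a regular point.
\end{lemma}

\begin{proof}
We may take $r=4$. The function $u\chi_D$ is a minimizer in $B_4$. Indeed, if $v$ competes with it, then $\max\{v,u\chi_{D^c}\}$ competes with $u$ and has energy at most $J(v)+J(u\chi_{D^c})$. By Lemma \ref{l:modica}, $w\chi_D\le(x_n)_+$ in $B_2$. Since $0\in\partial D$, Lemma \ref{l:barrier}(b) shows that equality holds at a point of $T$. There $\nabla w=e_n$, so $w=x_n$ in $\{x_n>0\}$ by Lemma \ref{l:modica}.

If $0$ were in the closure of $\{w>0\}\cap\{x_n<0\}$, the same argument would give $w=|x_n|$, which Lemma \ref{l:lift} excludes. Thus $w=(x_n)_+$ near $0$.
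\end{proof}

\section{Singular set estimates}\label{s:dim}

We prove two estimates for global minimizers. The first uses a blow-up argument from \cite{P2,T}.

\begin{lemma}\label{l:n-1}
If $u$ is a global minimizer, then $\Hm^{n-1}(\Sigma)=0$.
\end{lemma}

\begin{proof}
Set $h:=s(1-|\nabla w|^p)w^{-1}\chi_{\{w>0\}}\ge0$. Test the equation $\Delta_pw=h$ with $\zeta\min\{(w/\eps-1)_+,1\}$, where $0\le\zeta\in C_c^\infty(\R^n)$, and let $\eps\to0$. This gives $\int h\zeta\le\int|\nabla\zeta|$, so $h\in L^1_{\rm loc}$. Consequently $r^{1-n}\int_{B_r(x)}h\to0$ as $r\to0$ for $\Hm^{n-1}$-a.e.\ $x$.

At such a point $x\in\Gamma$, a blow-up $\bar w$ has $|\nabla\bar w|=1$ in $\{\bar w>0\}$. By Lemma \ref{l:modica}, this set consists of one or two half-spaces. By Lemma \ref{l:half}, $\bar w$ is regular at $0$, and so $x\notin\Sigma$.
\end{proof}

The second combines the translation argument of Savin and Valdinoci \cite{SV} with the identity of Sternberg and Zumbrun \cite{SZ}. It requires no regularity of $\Gamma$.

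\begin{lemma}\label{l:n-2}
If $u$ is a global minimizer, then $\Hm^{n-2+a}(\Sigma)=0$.
\end{lemma}

\begin{proof}
Let $0\in\Sigma$, and write $q=|\nabla u|$ and $\nu=\nabla u/q$ in $G$.

\textit{Step 1.} We show that, for a universal $c_2>0$ and all $0\le\psi\in C_c^\infty(G\cap B_2)$,
\begin{equation}\label{gain}
\mathcal G(u,\psi):=c_2\int q^{p-1}|\nabla\nu|^2\psi-\int q^{p-2}|\nabla\psi|^2\le C .
\end{equation}
Fix $\zeta\in C_c^\infty(B_3)$ equal to $1$ in $B_2$, and a unit vector $e$. Let $\tilde v_t(x):=u(x+t\zeta(x)e)$ and $v_t:=\max\{u,\tilde v_t\}$. All energies are computed in $B_3$. After a change of variables, $J(\tilde v_t)$ is a smooth function of $t$ with universally bounded second derivative and a minimum at $t=0$. Therefore
$$
J(v_t)=J(u)+J(\tilde v_t)-J(\min\{u,\tilde v_t\})\le J(u)+Ct^2\le J(v_t+t\psi)+Ct^2 .
$$
As $t\downarrow0$, $(v_t-u)/t\to(\partial_eu)_+$ weakly-$*$ in $W^{1,\infty}$ near the support of $\psi$. Expanding to second order and using \eqref{EL}, we get
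$$
-Q((\partial_eu)_+,\psi)-\tfrac12Q(\psi,\psi)\le C,
$$
where
\begin{equation}\label{Q}
Q(\xi,\psi):=\int\left(A(\nabla u)\nabla\xi\cdot\nabla\psi-\gamma(1-\gamma)u^{\gamma-2}\xi\psi\right)dx.
\end{equation}
The average of $(\partial_eu)_+$ over $e$ is a dimensional multiple of $q$. Differentiating \eqref{EL} and using $\nabla q=\sum_i\nu_i\nabla\partial_iu$, we find
$$
-Q(q,\psi)=\int q\,\psi\sum_iA(\nabla u)\nabla\nu_i\cdot\nabla\nu_i .
$$
Averaging over $e$ thus gives \eqref{gain}.

\textit{Step 2.} We claim that $\nabla\nu\not\equiv0$ in $G\cap B_1$. Otherwise, for a blow-up $\bar u$, the direction of $\nabla\bar u$ is locally constant in $G(\bar u)$. Then $\nabla\bar u$ is constant on the hyperplane through any $x\in G(\bar u)$ orthogonal to $\nabla\bar u(x)$, by connectedness. Two such hyperplanes must be parallel. Hence $\bar u$ is one-dimensional and vanishes on a hyperplane through $0$. By Lemma \ref{l:half} it is regular at $0$, a contradiction.

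It follows that $\mathcal G(u,\psi)>0$ when $\psi$ is a small multiple of a suitable bump function. The class of global minimizers singular at $0$ is compact. So there is a universal $\theta\in(0,1/2)$ such that each of them admits $\psi\ge0$, supported in $G\cap B_1\cap\{w\ge2\theta\}$, with $\mathcal G(u,\psi)\ge\theta$.

\textit{Step 3.} For $j\ge1$, take a maximal $2\theta^j$-separated subset of $\Sigma\cap B_1$, and let $N_j$ be its cardinality. For each of its points $x$, Step 2 and scaling give $\psi\ge0$ with
$$
\operatorname{supp}\psi\subset G\cap B_{\theta^j}(x)\cap\{2\theta^{j+1}\le w\le\theta^j\},\qquad\mathcal G(u,\psi)\ge\theta\cdot\theta^{j(n-2+a)} .
$$
These supports are pairwise disjoint as $x$ and $j$ vary. Applying \eqref{gain} to finite sums, we obtain $\sum_jN_j\theta^{j(n-2+a)}\le C$. The terms of this series tend to zero, so $\Hm^{n-2+a}(\Sigma\cap B_1)=0$. The lemma follows by scaling.
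\end{proof}

A standard compactness argument now gives \eqref{dim}.

\begin{theorem}\label{t:dim}
There is a universal $\delta>0$ such that every minimizer satisfies $\Hm^{d-\delta}(\Sigma)=0$, where $d:=n-\max\{1,2-a\}$.
\end{theorem}

\begin{proof}
We claim that there are $\delta\in(0,d)$ and $R\ge2$ with the following property. If $u$ is a minimizer in $B_R$ with $0\in\Sigma$, then $\Sigma\cap\overline{B_1}$ is covered by finitely many balls centered on it, with radii $r_i\le1/2$ and $\sum r_i^{d-\delta}\le1/2$.

If not, there are counterexamples $u_k$ with $R=k$ and $\delta=1/k$, converging to a global minimizer $u$. By the two lemmas, $\Sigma(u)\cap\overline{B_1}$ is covered by finitely many open balls with radii $r_i\le1/4$ and $\sum(2r_i)^d\le1/4$. By Theorem \ref{t:smooth}, they cover $\Sigma(u_k)\cap\overline{B_1}$ for large $k$. Recentering them and doubling their radii, we reach a contradiction.

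Iterating the claim $j$ times gives a cover with radii at most $2^{-j}$ and $\sum r_i^{d-\delta}\le2^{-j}$. This proves the theorem.
\end{proof}

\section{Nodal domains in the plane}\label{s:nodal}

From now on $n=2$. A \textit{continuum} is a compact connected set. We first show that the zero set cannot be attached to a singular point.

\begin{lemma}\label{l:cont}
Let $0\in\Sigma(u)$. The only continuum in $\{u=0\}$ containing $0$ is $\{0\}$. Consequently, the component of $\{u\le t\}$ containing $0$ shrinks to $\{0\}$ as $t\downarrow0$. If $u$ is global, then every component of every set $\{u\le t\}$ is bounded.
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $w$ be any global minimizer, $E\subset\{w=0\}$ a continuum, and $x,y\in E$. We show that $w=0$ on the segment $[x,y]$.

Suppose $w(z)>0$ at a point $z$ of the segment. Let $\ell$ be the line through $x$ and $y$, and let $D^\pm$ be the two components of $\{w>0\}\setminus\ell$ containing small half-discs centered at $z$. If both were unbounded, we could find an arc in $\{w>0\}$ that crosses $\ell$ at $z$, meets it nowhere else, and ends on the boundary of a large disc containing $E$. This arc would separate $x$ from $y$ in the disc, which is impossible. So $D^+$, say, is bounded. Apply Lemma \ref{l:half} at a point of $\overline{D^+}$ farthest from $\ell$. It shows that $w>0$ in a half-plane containing $\ell$, a contradiction.

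\textit{Step 2.} Suppose that the first assertion fails. Hausdorff limits of continua are continua, so after a blow-up we may assume that $w$ is global, singular at $0$, and vanishes on a continuum joining $0$ to $\partial B_1$. By Step 1,
$$
K:=\{x:\ w=0\text{ on }[0,x]\}
$$
is closed, convex and different from $\{0\}$. Step 1 also shows that $K$ contains every closed disc in $\{w=0\}$ that meets $K$. Hence $0\in\partial K\subset\Gamma$.

Take $y_k\in\partial K\setminus\{0\}$ with $y_k\to0$ and $y_k/|y_k|\to y$, and blow up at the scales $|y_k|$. The limit $\bar w$ vanishes on the tangent cone of $K$ at $0$, in particular on the ray through $y$. Moreover, $y$ is a free boundary point of $\bar w$. By Lemma \ref{l:half} at $y$, $\bar w$ is positive and linear in a half-plane bounded by the line through $0$ and $y$. By the same lemma at $0$, the origin is regular for $\bar w$. This is a contradiction.

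The second assertion follows by taking Hausdorff limits. If $\{u\le t\}$ had an unbounded component, a blow-down would vanish on a continuum joining $0$ to $\partial B_1$. This contradicts the first assertion.
\end{proof}

The next lemma deals with the critical points of $u$, where the equation degenerates.

\begin{lemma}\label{l:crit}
Let $u$ be a minimizer in a disc $B$.
\begin{enumerate}
\item[(a)] The set of critical values of $u$ has measure zero.
\item[(b)] If $O\Subset B$ is open and connected and $\nabla u=0$ on $\partial O$, then $u\equiv0$ in $O$.
\item[(c)] Let $u$ and $\tilde u$ be global minimizers, both singular at $0$. If $u=\tilde u$ and $\nabla u=\nabla\tilde u$ on a line segment that meets $G(u)$, then $u\equiv\tilde u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{l:sob} and (B4). In particular, $u$ is constant on every connected subset of $\{\nabla u=0\}$.

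For (b), let $\hat O\Subset B$ be obtained by filling the holes of $O$. Its boundary is connected and contained in $\partial O$, so $u$ equals a constant $t$ on it. Since $u$ is $p$-subharmonic, either $u\equiv t$ or $u<t$ in $\hat O$. In the second case, Hopf's lemma in an interior touching disc gives a point of $\partial\hat O$ where $\nabla u\ne0$. So $u\equiv t$, and $t=0$ by \eqref{EL}.

For (c), we first note that $G(u)$ is connected. Otherwise, by (B5), some component $E$ of $\{\nabla u=0\}$ separates two points of $G(u)$. As $u$ is constant on $E$, Lemma \ref{l:cont} shows that $E$ is bounded. One of the two points then lies in a bounded component of $\R^2\setminus E$, contradicting (b).

Near a point of the segment in $G(u)$, both functions are analytic solutions of \eqref{EL} with the same noncharacteristic Cauchy data, so they coincide there. The set of points of $G(u)$ near which $u=\tilde u$ is open, and it is relatively closed by analyticity. Thus $u=\tilde u$ in $G(u)$, and likewise in $G(\tilde u)$. Elsewhere both gradients vanish, so $u\equiv\tilde u$.
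\end{proof}

A \textit{nodal domain} of a continuous function $d$ is a component of $\{d\ne0\}$.

\begin{lemma}\label{l:nodal}
If $u$ and $\tilde u$ are minimizers in a disc $B$, then no nodal domain of $u-\tilde u$ is compactly contained in $B$.
\end{lemma}

\begin{proof}
Suppose $D\Subset B$ is a component of $\{u>\tilde u\}$. Set
$$
v:=\tilde u+(u-\tilde u)\chi_D,\qquad v':=u-(u-\tilde u)\chi_D .
$$
They compete with $\tilde u$ and $u$ respectively, and $J(v)+J(v')=J(\tilde u)+J(u)$. Hence $v$ is a minimizer, and it is $C^1$. Since $v\ge\tilde u$ with equality on $\partial D$, we have $\nabla v=\nabla\tilde u$ on $\partial D$. If this gradient were nonzero at some point of $\partial D$, the strong maximum principle would give $v=\tilde u$ nearby, which is false. So $\nabla v=0$ on $\partial D$, and $v\equiv0$ in $D$ by Lemma \ref{l:crit}(b). But $v=u>0$ in $D$.
\end{proof}

The following count is the key step of the paper.

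\begin{lemma}\label{l:count}
Let $u$ and $\tilde u$ be minimizers in a disc $B$ centered at $0$, and suppose that $d:=u-\tilde u$ is even or odd in $x_2$. On the $x_1$-axis, set $d^*:=d$ in the even case and $d^*:=\partial_2d$ in the odd case.
\begin{enumerate}
\item[(a)] Let $O\Subset B$ be open. If $d^*$ has alternating signs at $N$ points $z_1<\dots<z_N$ of the axis lying in $O$, then $\partial O\cap\{d\ne0\}$ has at least $N$ components.
\item[(b)] If $0\in\Sigma(u)$, then for some $r>0$ the function $d^*$ does not change sign on $\{0<x_1<r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At points of $\{x_2>0\}$ close to $z_i$, $d$ has the sign of $d^*(z_i)$. Let $D_i$ be the nodal domain containing these points. We claim that the $D_i$ are distinct.

Suppose $D_i=D_j$ with $i<j$, and say $d>0$ there. Then $d<0$ in $D_{i+1}$, and $i+1<j$. In the even case, join $z_i$ to $z_j$ by a path in $D_i$, fold it into $\{x_2\ge0\}$, and close it with its mirror image. In the odd case, $d=0$ on the axis. We then join $z_i$ to $z_j$ by a path that lies in $D_i\subset\{x_2>0\}$ except for its endpoints, and close it with the segment $[z_i,z_j]$. In both cases we get a closed curve in $B\cap\{d\ge0\}$ with nonzero winding number around the points just above $z_{i+1}$. Hence $D_{i+1}\Subset B$, contradicting Lemma \ref{l:nodal}.

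Each $D_i$ meets $O$ and, by Lemma \ref{l:nodal}, is not contained in it. So each $D_i$ meets $\partial O$, and (a) follows.

(b) By Lemmas \ref{l:cont} and \ref{l:crit}(a), there is a common regular value $t>0$ of $u$ and $\tilde u$ such that the component $O$ of $\{u<t\}$ containing $0$ satisfies $O\Subset B$. Its boundary is a finite union of analytic closed curves, on which $d=t-\tilde u$. At a zero of $d$ on $\partial O$ we have $\tilde u=t$, so $\tilde u$ is analytic nearby. Hence on each of these curves $d$ either vanishes identically or has finitely many zeros. By (a), $d^*$ changes sign only finitely many times in $O$.
\end{proof}

\section{Blow-ups at singular points}\label{s:blow}

We now apply Lemma \ref{l:count} three times. We start with reflections, and write $\partial_\theta$ for the angular derivative.

\begin{lemma}\label{l:sym}
Let $\bar u$ be a blow-up of $u$ at $0\in\Sigma(u)$. Let $S^\pm$ be the set of directions $e\in\mathbb S^1$ such that $\pm\partial_\theta\bar u\ge0$ on the whole ray through $e$. Then $S^+\cup S^-=\mathbb S^1$, the set $S:=S^+\cap S^-$ is nonempty, and $\bar u$ is symmetric about the line $\R e$ for every $e\in S$.
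\end{lemma}

\begin{proof}
Given a direction, rotate it to $e_1$ and apply Lemma \ref{l:count}(b) with $\tilde u(x)=u(x_1,-x_2)$. Here $d^*=2\partial_2u$, so $\partial_\theta u$ does not change sign on the ray near $0$. By $C^1$ convergence, $\partial_\theta\bar u$ does not change sign on the entire ray. Thus the closed sets $S^\pm$ cover $\mathbb S^1$.

If they were disjoint, one of them would be all of $\mathbb S^1$. As $\partial_\theta\bar u$ has zero mean on circles, it would then vanish identically, and so $S=\mathbb S^1$. Hence $S\ne\emptyset$.

For $e\in S$, the function $\bar u$ and its reflection have the same values and gradients on the ray through $e$. This ray meets $G(\bar u)$, since otherwise $\bar u$ would vanish on it, contrary to Lemma \ref{l:cont}. Lemma \ref{l:crit}(c) gives the symmetry.
\end{proof}

Next we use dilations.

\begin{lemma}\label{l:hom}
Let $u$ be a global minimizer, even in $x_2$, with $0\in\Sigma(u)$. Then every blow-up of $u$ at $0$ is homogeneous of degree $\beta$ and positive in $\R^2\setminus\{0\}$.
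\end{lemma}

\begin{proof}
By Lemma \ref{l:modica}, $f(\tau):=e^{-\tau}w(e^\tau,0)$ is bounded and Lipschitz. Fix $\sigma\in\R$ and apply Lemma \ref{l:count}(b) with $\tilde w=w_\lambda$, $\lambda=e^\sigma$. We find that $f(\tau+\sigma)-f(\tau)$ does not change sign near $-\infty$. Its integrals over intervals are bounded by $2|\sigma|\sup f$, so it is integrable near $-\infty$. Being Lipschitz, it tends to $0$ as $\tau\to-\infty$.

Consequently, every blow-up satisfies $\bar w(x_1,0)=bx_1$ for $x_1>0$, with a constant $b$. By Lemma \ref{l:cont}, $b>0$. Since $\bar w$ is even in $x_2$, the functions $\bar w$ and $\bar w_\lambda$ have the same values and gradients on this ray. By Lemma \ref{l:crit}(c), $\bar w=\bar w_\lambda$ for all $\lambda>0$. Finally, $\bar w$ vanishes on no ray, again by Lemma \ref{l:cont}.
\end{proof}

Translations complete the description of singular points.

\begin{theorem}\label{t:isol}
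Let $n=2$ and $0\in\Sigma(u)$. Then
$$
\liminf_{x\to0}\frac{u(x)}{|x|^\beta}>0 .
$$
Moreover, some blow-up of $u$ at $0$ is homogeneous of degree $\beta$ and positive in $\R^2\setminus\{0\}$.
\end{theorem}

\begin{proof}
The second assertion follows from Lemmas \ref{l:sym} and \ref{l:hom}, by blowing up twice. If the first fails, some blow-up $\bar u$ vanishes at a point $y\ne0$.

We may assume that $y/|y|\in S$. Indeed, otherwise $y/|y|$ lies in an open arc of $\mathbb S^1\setminus S$ with endpoints in $S$. By connectedness, this arc is contained in $S^+$ or in $S^-$. So $\bar u$ is monotone on the corresponding arc of $\partial B_{|y|}$, and it vanishes at one of the endpoints. After a rotation, $\bar u$ is therefore even in $x_2$, and $y=(y_1,0)$ with $y_1>0$.

By Lemma \ref{l:cont}, $\bar u(\cdot,0)$ does not vanish identically on $[-1,0]$ or on $[0,y_1]$. Hence $\partial_1\bar u$ takes the signs $-,+,-$ at three points $z_1<0<z_2<z_3<y_1$ of the axis. For small $h>0$, so does the even function
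$$
d:=\bar u(\cdot+he_1)-\bar u .
$$

Now apply Lemma \ref{l:hom} to a blow-down of $\bar u$. We get radii $R_k\to\infty$ such that $\bar w_{R_k}$ converges to a $1$-homogeneous minimizer $v$, positive away from $0$. Its gradient does not vanish there, so the convergence is smooth near $\partial B_1$. By homogeneity, $D^2v=\mu\,e_\theta\otimes e_\theta$ on $\partial B_1$, where $e_\theta$ is the unit tangent and $\mu$ is a function. By Lemma \ref{l:modica}, $|\nabla v|<1$, so $\Delta_pv>0$ and $\mu>0$. Thus, on $\partial B_1$,
$$
\partial_\theta\partial_1v=-\mu\sin\theta,\qquad\partial_1v(-e_1)<0<\partial_1v(e_1).
$$
It follows that $\partial_1v$ has exactly two zeros on $\partial B_1$, both simple.

Fix $k$ so large that the same is true for $\partial_1\bar w$ on $\partial B_{R_k}$, and that $z_1,z_2,z_3\in B_{R_k}$. For small $h$, the set $\partial B_{R_k}\cap\{d\ne0\}$ then has exactly two components. By Lemma \ref{l:count}(a) it has at least three, a contradiction.
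\end{proof}

\section{The critical exponent}\label{s:crit}

It remains to decide when the homogeneous minimizers of Theorem \ref{t:isol} exist. Note that
$$
\gamma\ge\gamma_*(p)\quad\Longleftrightarrow\quad\Lambda:=\frac{(p-1)a^2}{4}\ge1 .
$$

\begin{lemma}\label{l:unstable}
If a global minimizer $u$ in $\R^2$ is homogeneous of degree $\beta$ and positive away from $0$, then $p>2$ and $\Lambda\ge1$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:lift}, $p>2$. Let $k:=-\gamma(p-2)/(2p)$. The functions $u^{2k-2}|\nabla u|^p$ and $u^{2k-2+\gamma}$ are homogeneous of degree $-2$. Denote by $I_1$ and $I_2$ their integrals over $\partial B_1$. The field $u^{2k-1}|\nabla u|^{p-2}\nabla u$ is homogeneous of degree $-1$, so its divergence has zero mean on circles. By \eqref{EL}, this means
$$
(1-2k)I_1=\gamma I_2 .
$$
Since $G=\R^2\setminus\{0\}$, minimality gives $Q(\psi,\psi)\ge0$ for all $\psi\in C_c^\infty(\R^2\setminus\{0\})$, with $Q$ as in \eqref{Q}. Take $\psi=u^k\zeta(L^{-1}\log|x|)$, where $0\not\equiv\zeta\in C_c^\infty(\R)$. Dividing by $L$ and letting $L\to\infty$, we get
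$$
\gamma(1-\gamma)I_2\le(p-1)k^2I_1 .
$$
Hence $(1-\gamma)(1-2k)\le(p-1)k^2$. Expanding, this is $(1-\gamma/p)^2\le(p-1)\gamma^2/4$, i.e., $\Lambda\ge1$.
\end{proof}

The converse is proved by a calibration. For $p=2$ and $n\ge3$, minimizing radial cones were found in \cite{SY} by means of foliations.

\begin{lemma}\label{l:radial}
If $p>2$ and $\Lambda\ge1$, then $w=\kappa^{-1/p}|x|$, with $\kappa:=(1+s)/s$, is a global minimizer in $\R^2$.
\end{lemma}

\begin{proof}
Write a competitor in $B_R$ as $\kappa^{-1/p}\omega$. It is bounded, since $p>2$. Discarding the angular derivative, it suffices to show that on almost every ray
\begin{equation}\label{1d}
\int_0^R\omega^a\big(|\omega'|^p+(p-1)\kappa\big)\,r\,dr\ge\frac{1+(p-1)\kappa}{2+a}\,R^{2+a},
\end{equation}
given that $\omega(R)=R$. Equality holds for $\omega=r$.

Let $m:=(p-1)a/2$, so that $m^2=(p-1)\Lambda$ and $am=2\Lambda$. Define $y=y(\xi)>0$ by
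$$
y^{p-1}=1+m(1-\xi)\quad\text{for }0\le\xi\le1,\qquad y^{p-1}=\xi^{-m}\quad\text{for }\xi\ge1,
$$
and define $W$ by
$$
W'(\xi)=p\,\xi^ay^{p-1},\qquad(2+a)W(1)=1+(p-1)\kappa .
$$
As $a>\beta-1$, $W$ is a $C^1$ function of $\xi^\beta$. So $r^{2+a}W(\omega/r)$ is locally absolutely continuous in $(0,R]$. It tends to $0$ as $r\to0$, because $|W(\xi)|\le C(1+\xi^{1+a})$.

By Young's inequality, $|\omega'|^p\ge py^{p-1}\omega'-(p-1)y^p$. With $\xi=\omega/r$, it follows that almost everywhere
$$
\omega^a\big(|\omega'|^p+(p-1)\kappa\big)r-\frac{d}{dr}\big(r^{2+a}W(\xi)\big)\ge r^{1+a}\Phi(\xi),
$$
where
$$
\Phi(\xi):=\xi^a\big((p-1)(\kappa-y^p)+p\,\xi y^{p-1}\big)-(2+a)W(\xi).
$$
Thus \eqref{1d} holds if $\Phi\ge0$. We have $\Phi(1)=0$ and $\Phi'=p\,\xi^{a-1}\Theta$, with
$$
\Theta:=1+s-sy^p-\xi y^{p-1}+\xi(\xi-y)(y^{p-1})' .
$$
So it is enough to show that $\Theta\ge0$ for $\xi\ge1$ and $\Theta\le0$ for $\xi\le1$.

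For $\xi\ge1$,
$$
\Theta=1+s+(m-s)\xi^{-m-a/2}-(1+m)\xi^{1-m}.
$$
Here $\Theta(1)=0$ and $(m+a/2)(m-s)=m^2-\Lambda\ge0$. Therefore
$$
\xi^m\Theta'=m^2-1-(m^2-\Lambda)\xi^{-1-a/2}\ge\Lambda-1\ge0 .
$$

For $\xi=1-t\in[0,1]$, convexity gives $y^p\ge1+p'mt$. Concavity, which uses $p\ge2$, gives $y\le1+at/2$. Since $sp'=a$,
\begin{align*}
-\Theta&=s(y^p-1)+\xi(1+mt)-1-m\xi(y-\xi)\\
&\ge amt+\xi mt-t-m\xi(1+a/2)t=t\,(2\Lambda-1-\xi\Lambda)\ge0 .\qedhere
\end{align*}
\end{proof}

Putting everything together, we arrive at our main result.

\begin{theorem}\label{mainresult}\label{t:main}
Let $1<p<\infty$ and $0<\gamma<1$, and let $u$ be a minimizer of \eqref{J} in $\Omega\subset\R^2$.
\begin{enumerate}
\item[(a)] The free boundary is the disjoint union of a $C^\infty$ embedded one-dimensional manifold, closed in $\Omega$, and a locally finite set $\Sigma$ of isolated zeros of $u$. Near each $x_0\in\Sigma$, $u$ is comparable to $|x-x_0|^{p/(p-\gamma)}$.
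\item[(b)] If $p\le2$, or if $p>2$ and $\gamma<\gamma_*(p)$, then $\Sigma=\emptyset$. In this range, every global minimizer in $\R^2$ with nonempty free boundary is, up to a translation, a half-plane solution.
\item[(c)] If $p>2$ and $\gamma\ge\gamma_*(p)$, then a positive multiple of $|x|^{p/(p-\gamma)}$ is a global minimizer in $\R^2$. Its trivial extension to $\R^n$ is a global minimizer whose singular set has dimension $n-2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from Theorems \ref{t:smooth} and \ref{t:isol} and from \eqref{harnack}.

In the range (b), $\Sigma=\emptyset$ by Theorem \ref{t:isol} and Lemma \ref{l:unstable}. If $u$ is global and $0\in\Gamma$, its blow-downs are therefore regular at $0$. Hence $w_{R_k}$ converges to a half-plane solution for some $R_k\to\infty$. Iterating Lemma \ref{l:improve} from the scale $R_k$ down to any fixed scale, and letting $k\to\infty$, we see that $w$ is a half-plane solution.

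Part (c) follows from Lemma \ref{l:radial} and Fubini's theorem.
\end{proof}

\appendix

\section{}\label{A}

Here we prove the two auxiliary results used above. The first concerns the linearized equation; see also \cite{DSS}.

\begin{lemma}\label{l:linear}
Let $\psi$ be continuous on $\overline{B_{1/2}}\cap\{x_n\ge0\}$, with $|\psi|\le1$. Suppose that, for smooth $\phi$, \eqref{lin} holds at every relative local minimum of $\psi-\phi$ in $B_{1/2}$, and the reverse inequality holds at every relative local maximum. Then $|\psi(x)-\psi(0)-b\cdot x'|\le C|x|^2$ for some $|b|\le C$.
\end{lemma}

\begin{proof}
After stretching $x_n$ and dilating, we may work in $B_1$ with the operator $x_nL$, where $L:=\Delta+(a/x_n)\partial_n$. On smooth functions even in $x_n$, $L$ equals $\Delta+a\partial_{nn}$ on $\{x_n=0\}$, so it obeys the maximum principle. Hence $P\mapsto L((1-|x|^2)P)$ is injective, and thus bijective, on the even polynomials of degree at most $N$, for each $N$. It follows that for every $\eta>0$ there is an even polynomial $P$ with $LP=0$ and $|P-\psi|\le\eta$ on $\partial B_1\cap\{x_n\ge0\}$.

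For $t>0$ we have $x_nL(P+tx_n)=ta>0$, also on $\{x_n=0\}$. So $\psi-P-tx_n$ attains its minimum on $\partial B_1$. Letting $t\to0$ and arguing in the same way from the other side, we get $|P-\psi|\le\eta$ in the half-ball.

For a radial cutoff $\zeta$ and a large constant $C$, we have $L(\zeta^2|\nabla_{x'}P|^2+CP^2)\ge0$. Since tangential derivatives of $P$ solve the same equation, $\nabla_{x'}P$ and $D^2_{x'}P$ are universally bounded in $B_{1/2}$. Finally, the identity
$$
\partial_nP=-x_n^{-a}\int_0^{x_n}t^a\Delta_{x'}P(x',t)\,dt
$$
gives $|\partial_nP|\le Cx_n$. So $P$ satisfies the desired estimate, and we let $\eta\to0$.
\end{proof}

The second is a local version of an estimate of Damascelli and Sciunzi \cite{DaS}.

\begin{lemma}\label{l:sob}
A minimizer $u$ belongs to $W^{2,1}_{\rm loc}(\{u>0\})$.
\end{lemma}

\begin{proof}
In $\{u>0\}$ the right hand side of \eqref{EL} is positive and locally Lipschitz. By difference quotients, $V:=|\nabla u|^{(p-2)/2}\nabla u\in W^{1,2}_{\rm loc}$. For $p\le2$, $\nabla u$ is a locally Lipschitz function of $V$, and we are done.

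For $p>2$, let $\mu:=(p-2)/p$, so that $\nabla u=|V|^{-\mu}V$. Test \eqref{EL} with $\zeta^2(|V|+\eps)^{-2\mu}$, where $\zeta$ is a cutoff. With $C$ depending on $u$ and $\zeta$ but not on $\eps$, we get
$$
\int\zeta^2(|V|+\eps)^{-2\mu}\le C+C\int\zeta^2(|V|+\eps)^{-\mu}|\nabla V| .
$$
By Young's inequality, $|V|^{-\mu}\in L^2_{\rm loc}$. The gradients of $(|V|+\eps)^{-\mu}V$ are then dominated by $C|V|^{-\mu}|\nabla V|\in L^1_{\rm loc}$, and the lemma follows as $\eps\to0$.
\end{proof}

\section{}\label{B}

The following published results were used in the proofs.

\begin{enumerate}
\item[(B1)] \cite{DT}. Let $u\ge0$, and let $\pm u$ belong to De Giorgi classes in $B_4$ with a bounded inhomogeneous term. Then $u$ is locally H\"older continuous and $\sup_{B_1}u\le C(\inf_{B_1}u+1)$, where $C$ depends only on the parameters of the classes.

\item[(B2)] \cite{To,V}. Bounded weak solutions of $\Delta_pu=f\in L^\infty$ satisfy interior $C^{1,\alpha}$ estimates. A nonconstant $p$-subharmonic $C^1$ function on a connected open set has no interior maximum. Its gradient is nonzero at a boundary maximum point where there is an interior touching ball.

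\item[(B3)] \cite[Theorem 1.2]{CT}. Let $a>-1$, and let $h\in C^{1,\alpha}(\overline{B_1^+})$ solve $\Div(y_n^aDF(\nabla h))=0$ in the half-ball $B_1^+$, with $y_n^aDF(\nabla h)\cdot e_n\to0$ as $y_n\to0$. Suppose $F$ is $C^{k,\alpha}$, $k\ge2$, and uniformly convex on a bounded connected open set containing the range of $\nabla h$. Then $h\in C^{k,\alpha}(\overline{B_{1/2}^+})$.

\item[(B4)] \cite{BKK}. The critical values of a function of class $C^1\cap W^{2,1}_{\rm loc}$ on an open subset of $\R^2$ form a set of measure zero.

\item[(B5)] \cite[Chapter V, Theorem 14.3]{N}. If a closed subset of $\R^2$ separates two points, then one of its components separates them.
\end{enumerate}

\end{document}
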